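\documentclass{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PK}{\mathbb{P}^1(K)}
\newcommand{\pw}{\mathbf{P}^1_K}
\newcommand{\hyp}{\mathbf{H}_K}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Counting classical repelling points\\
and the measure of maximal entropy on $\PK$}
\author{Claude}
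\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a rational function over a complete, algebraically closed non-archimedean field $K$ of any characteristic, with at least three repelling periodic points in $\PK$. We prove that the action of $R$ on $\PK$ has a unique measure of maximal entropy. The repelling periodic points in $\PK$ equidistribute to this measure, and their number grows at the rate given by its entropy. This is the analogue of Lyubich's theorem on the classical line, and it was known only for positive Lyapunov exponent. When the exponent is zero, asymptotically exactly half of the periodic points are repelling. When it is negative, the limit is not the equilibrium measure but a new measure, whose own Lyapunov exponent is zero. The starting point is a sharp equidistribution estimate for Bottiglione's measures on non-attracting subtrees.
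\end{abstract}

\section{Introduction}

\paragraph{Background and motivation.}
A complex rational function of degree $d\ge2$ has a unique measure of maximal entropy, and its repelling periodic points equidistribute to that measure \cite{Lyu}. Now let $K$ be algebraically closed and complete for a nontrivial non-archimedean absolute value, and let $R\in K(z)$ have degree $d\ge2$. The equilibrium measure $\nu_R$ on the Berkovich line $\pw$ need not maximize entropy, and it may give no mass to $\PK$ \cite{FRL10}. Favre and Rivera-Letelier proposed the following substitute for the complex theorem.

\begin{conj}[\cite{FRL26}; Conjecture 2 in \cite{Bot}]
The function $R$ has a unique measure of maximal entropy on $\pw$, and the repelling fixed points of $R^n$ in $\pw$, counted without weights, equidistribute to it.
\end{conj}

Let $\Rep_n$ be the set of repelling fixed points of $R^n$ that lie in $\PK$, and let $L(R)=\int\log\|R'\|\,d\nu_R$ be the Lyapunov exponent. If $L(R)>0$, then $\#\Rep_n\sim d^n$ and $\Rep_n$ equidistributes to $\nu_R$. This is \cite[Th\'eor\`eme B]{FRL26}, whose proof follows Briend and Duval \cite{BD}. Bottiglione \cite{Bot} counted the non-attracting subtrees of the fixed locus and deduced that the type II repelling points are then negligible, which settles the conjecture for $L(R)>0$.

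In positive residue characteristic, wild ramification allows $L(R)\le0$ even when there are many repelling points in $\PK$. The results we know of in that range concern the density of repelling points in the classical Julia set \cite{Bez,FNW,Tru}. They do not give the number of these points or their distribution. We determine both.

\paragraph{Main results.}
Invariant measures are always Radon probability measures on $\pw$.

\begin{theorem}\label{main}
Suppose that $R$ has at least three repelling periodic points in $\PK$. Among the invariant measures carried by $\PK$ there is exactly one, $\mu_R$, of maximal entropy. It is mixing, its support is the Julia set, and its entropy $h_R$ is positive. Moreover,
\[
\frac1n\log\#\Rep_n\longrightarrow h_R,
\qquad
\frac1{\#\Rep_n}\sum_{x\in\Rep_n}\delta_x\longrightarrow\mu_R\quad\text{weakly on }\pw .
\]
If $L(R)\ge0$, then $\mu_R=\nu_R$ and $h_R=\log d$. If $L(R)<0$, then $h_R<\log d$ and $\int\log\|R'\|\,d\mu_R=0$.
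\end{theorem}

Some hypothesis is needed, since a function with good reduction has no repelling point in $\PK$. Over $\mathbb{C}_p$ one such point implies infinitely many \cite{Bez}. For $L(R)<0$ the proof identifies $h_R$ as the minimum of a pressure function (Proposition \ref{measure}).

With the normalization $d^{-n}$ we have a statement with no hypothesis. Its first case is the theorem of \cite{FRL26} recalled above.

\begin{theorem}\label{half}
For every $R$ of degree $d\ge2$ we have $d^{-n}\sum_{x\in\Rep_n}\delta_x\to\theta\,\nu_R$ with $\theta\in\{0,\frac12,1\}$. If $L(R)>0$, then $\theta=1$. If $L(R)<0$, then $\theta=0$. If $L(R)=0$, then either $\theta=\frac12$, or $R$ has at most two repelling periodic points in $\PK$.
\end{theorem}

This extends the known range of the conjecture to exponent zero.

\begin{theorem}\label{conj}
If $L(R)\ge0$ and $R$ has at least three repelling periodic points in $\PK$, then the conjecture holds for $R$, and the measure is $\nu_R$.
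\end{theorem}

For $L(R)<0$ we do not compare $h_R$ with the entropy of measures carried by $\hyp=\pw\smallsetminus\PK$. In that range we prove the form of the conjecture on $\PK$ given by Theorem \ref{main}, and make no claim about its form on all of $\pw$.

\begin{ex}
Let $K=\mathbb{C}_p$, let $\gamma\in(1,2)$ be rational, and take $|a|>1>|b|$ with $|pa|=|b|^\gamma$. Set
\[
R=a(Q^p-1),\qquad Q=1+b^{-2}z(z-1)(z-b).
\]
The preimage of the closed unit disk lies in three disks, about $0$, $b$ and $1$. Each contributes degree $p$, and $|R'|$ equals $|b|^{\gamma-1}$, $|b|^{\gamma-1}$, $|b|^{\gamma-2}$ on them. Counting itineraries gives
\[
\#\Rep_n=p^n\sum_{k>(\gamma-1)n}\binom nk2^{n-k},\qquad L(R)=\bigl(\gamma-\tfrac43\bigr)\log|b| .
\]
For $\gamma=\frac43$ we get $\#\Rep_n\sim\frac12(3p)^n$. For $\gamma=\frac32$ we get $h_R=\log(2\sqrt2\,p)<\log(3p)$.
\end{ex}

Several ideas below come from complex and smooth dynamics. The dichotomy between a central limit theorem and a coboundary is Zdunik's \cite{Zdu}, and it also underlies \cite[Th\'eor\`eme B(2)]{FRL26}. Studying positive powers of the derivative on a Sobolev space, after a change of metric at finitely many points, is the method of Makarov and Smirnov \cite{MS}. The closing argument is Katok's \cite{Kat}, and Lemma \ref{nonneg} is an easy analogue of a theorem of Przytycki \cite{Prz}. It is remarked in \cite{FRL26} that $\nu_R$ is the only measure of maximal entropy when $\nu_R(\PK)=1$. We include a proof.

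\paragraph{Organization of the paper.}
Section \ref{prelim} fixes notation and bounds entropy by a spectral radius. Section \ref{counting} sharpens the equidistribution theorem of \cite{Bot}, and then proves Theorems \ref{half} and \ref{conj} and the case $L(R)\ge0$ of Theorem \ref{main}. Section \ref{negative} treats $L(R)<0$.

\section{Preliminaries}\label{prelim}

If $R$ is inseparable, then $\Rep_n=\varnothing$ and $L(R)=-\infty$, so there is nothing to prove. We assume that $R$ is separable. Write $X=\pw$, $\nu=\nu_R$, $L=L(R)$ and $J=\supp\nu$, and set
\[
S_nu=\sum_{j<n}u\circ R^j,\qquad R_*f(y)=\sum_{R(x)=y}\deg_R(x)f(x).
\]
The letter $C$ stands for constants independent of $n$. General references are \cite{BR,Ben}.

We use the following facts from \cite{FRL10}. The measure $\nu$ is mixing, $R^*\nu=d\,\nu$, and $\nu$ has no atoms unless $J$ is a single type II point. There is an exceptional set of at most two points, disjoint from $J$, such that $d^{-n}(R^n)^*\mu\to\nu$ for every probability measure $\mu$ not charging it. Recall also that a periodic point in $\PK$ lies in $J$ exactly when it is repelling.

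\subsection{Potentials}

Let $\alpha$ be the Gauss point and $\lambda$ the length measure on $X$. Set
\[
\ip xy=\lambda([\alpha,x]\cap[\alpha,y]),\qquad \ell(x)=\ip xx,\qquad U_\eta(x)=\int\ip xy\,d\eta(y).
\]
On $\PK$ the chordal distance is $e^{-\ip xy}$. With the sign convention of \cite{BR,Bot}, we have $\Delta U_\eta=\eta-\eta(X)\delta_\alpha$, and $\Delta$ commutes with pullback and pushforward.

A \textbf{test function} is a function $f=c+U_\eta$, where $\eta$ is a finite real combination of Dirac masses in $\hyp$. Equivalently, $f$ is piecewise affine on a finite subgraph and locally constant off it. Test functions are dense in $C(X)$ and stable under $\max$. A \textbf{quasi-finite subgraph} is the span of finitely many points of $X$.

The potential $U_\nu$ is bounded and H\"older continuous \cite[\S3]{FRL10}. So $C_0=\sup U_\nu$ is finite, and
\begin{equation}\label{holder}
\nu\{x:\ip xy>r\}\le Ce^{-r/C}\qquad(y\in X,\ r\ge0).
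\end{equation}
For $F=R^n$ we have
\begin{equation}\label{pull}
U_{F^*\delta_y}(x)=U_{F^*\delta_\alpha}(x)+\ip{F(x)}y-\ip{F(\alpha)}y ,
\end{equation}
because both sides have the same Laplacian in $x$ and vanish at $\alpha$. Subtracting the $\nu$-average in $y$ gives
\begin{equation}\label{pre}
\bigl|U_{F^*\delta_y}(x)-d^nU_\nu(x)\bigr|\le\ell(y)+C_0\qquad(x\in X,\ y\in\hyp).
\end{equation}

Along a segment, off a finite set, $R$ multiplies lengths by $\deg_R$. Hence, for $w\ge0$ vanishing off countably many segments,
\begin{equation}\label{change}
\int\sum_{R(x)=y}w(x)\,d\lambda(y)=\int w\deg_R\,d\lambda .
\end{equation}
We write $\varphi'$ for the derivative of a function $\varphi$ along segments leaving $\alpha$.

\subsection{The spherical derivative}

Let $\psi=\log\|R'\|$, where $\|R'\|=|R'|\max(1,|z|)^2/\max(1,|R|)^2$. Then $S_n\psi=\log\|(R^n)'\|$. So a fixed point $x\in\PK$ of $R^n$ is repelling exactly when $S_n\psi(x)>0$.

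Let $\Ram$ be the ramification divisor, viewed as a measure of mass $2d-2$. Its mass at $x\in\PK$ is at least $\deg_R(x)-1$, and is zero if $\deg_R(x)=1$. Comparing Laplacians,
\[
\psi=\psi(\alpha)+2U_{R^*\delta_\alpha}-U_{\Ram}.
\]
By this formula and \eqref{pull}, there is $A>0$ such that
\begin{equation}\label{lip}
|\psi+U_{\Ram}|\le A,\qquad \ip{R(x)}{R(y)}\ge\ip xy-A\quad(x,y\in X).
\end{equation}
We also use the inequality of \cite{FRL26}
\begin{equation}\label{sub}
\psi\le\ell-\ell\circ R\quad\text{on }\hyp ,
\end{equation}
which is an equality at type II points of local degree one. In particular $S_n\psi\le0$ at every fixed point of $R^n$ in $\hyp$.

Let $B(x,r)\subset\PK$ denote the open chordal ball. By \eqref{lip}, in isometric coordinates centred at $x$ and $R(x)$ we have $R=\sum_{j\ge1}c_jz^j$ with $|c_1|=e^{\psi(x)}$ and $|c_j|\le e^{Aj}$. This gives the following.

\begin{lemma}\label{taylor}
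For $r\le e^{-A}$, the function $R$ is Lipschitz on $B(x,r)$ with constant $\max(e^{\psi(x)},e^{2A}r)$. If $e^{2A}r<e^{\psi(x)}$, it is a similarity of ratio $e^{\psi(x)}$ from $B(x,r)$ onto $B(R(x),re^{\psi(x)})$.
\end{lemma}

\subsection{Invariant measures}

A Radon measure carried by $\PK$ is carried by a separable complete subspace. Ergodic decomposition, natural extensions and metric recurrence therefore apply to it.

\begin{rmk}\label{cob}
Let $\mu$ be ergodic and let $u,v$ be bounded above. If $u-v=w\circ R-w$ with $w$ measurable and finite almost everywhere, then $\int u\,d\mu=\int v\,d\mu$. Indeed, $(w\circ R^n-w)/n\to0$ in probability, and Birkhoff's theorem applies to $u$ and $v$. By \eqref{sub}, it follows that an ergodic measure with $\int\psi\,d\mu>0$ is carried by $\PK$.
\end{rmk}

\begin{lemma}\label{nonneg}
If $\mu$ is ergodic, non-atomic and carried by $\PK$, then $\int\psi\,d\mu\ge0$.
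\end{lemma}

\begin{proof}
Otherwise $\psi_M=\max(\psi,-M)$ has negative integral for some $M$. Take a recurrent point $x$ with $S_n\psi_M(x)\to-\infty$. By Lemma \ref{taylor} there is $r>0$ such that every $R^n$ is Lipschitz on $B(x,r)$ with constant $e^{S_n\psi_M(x)}$. Some $R^n$ then contracts $B(x,r)$ into itself, so the recurrent point $x$ is periodic. This applies to almost every $x$, which is impossible for a non-atomic ergodic measure.
\end{proof}

For continuous $g\ge0$ put $\cL_g\varphi=R_*(g\varphi)$ and $g_n=\prod_{j<n}g\circ R^j$. The spectral radius of $\cL_g$ on $C(X)$ is $r(g)=\inf_n\|\cL_g^n1\|_\infty^{1/n}$. Note that $g_n\le\|\cL_g^n1\|_\infty$.

\begin{lemma}\label{entropy}
Let $g\ge0$ be continuous, piecewise $C^1$ on a quasi-finite subgraph and locally constant off it, with $\int|g'|\,d\lambda<\infty$. Then $h_\mu+\int\log g\,d\mu\le\log r(g)$ for every invariant measure $\mu$.
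\end{lemma}

\begin{proof}
Since $r(g)$ is upper semicontinuous in $g$, we may replace $g$ by $g+\varepsilon$ and assume $g>0$. We use the variational principle on compact Hausdorff spaces \cite{Mis}. It suffices to bound $\sum_{x\in Y}g_n(x)$ for finite sets $Y$ that are separated in the following sense. There is a fixed finite set $\mathcal F$ of test functions, and any two points of $Y$ have values differing by at least $1$ under some $f\circ R^j$ with $f\in\mathcal F$ and $j<n$.

Put $v=\sum_{f\in\mathcal F}\sum_{j<n}|(f\circ R^j)'|$. For $x\in Y$ let $I_x$ be the longest segment from $x$ towards $\alpha$ with $\int_{I_x}v\,d\lambda\le\frac13$. These segments are disjoint, so equality holds for all but at most one of them. Since $g_n(x)\le\inf_{I_x}g_n+\int_{I_x}|g_n'|\,d\lambda$, we get
\[
\sum_{x\in Y}g_n(x)\le\sup g_n+\int g_n\bigl(3v+|(\log g_n)'|\bigr)\,d\lambda .
\]
For $w\in\mathcal F\cup\{\log g\}$ and $j<n$, formula \eqref{change} gives
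\[
\int g_n\,|(w\circ R^j)'|\,d\lambda\le\|\cL_g^j1\|_\infty\,\|\cL_g^{n-j}1\|_\infty\int|w'|\,d\lambda .
\]
So the sum over $Y$ is at most $r(g)^ne^{o(n)}$.
\end{proof}

\section{Counting with non-attracting subtrees}\label{counting}

\subsection{A sharp equidistribution estimate}

Let $\tau_n$ be the measure $\tau^\alpha_{R^n}$ of \cite{Bot}. We need the following properties.

\begin{thm}[\cite{Bot}, Theorem 1 and Propositions 3.9, 3.13]\label{bot}
The measure $\tau_n$ is positive, has mass $d^n$, and is supported on finitely many fixed points of $R^n$. It gives mass $1$ to each point of $\Rep_n$, and mass at least $\deg_{R^n}(\zeta)-1$ to each type II fixed point $\zeta$. If $\cD$ is an open disk with boundary point $\zeta\in\hyp$ and $\alpha\notin\cD$, then $\tau_n(\cD)=(R^n)^*\delta_\zeta(\cD)$.
\end{thm}

It is shown in \cite{Bot} that $d^{-n}\tau_n\to\nu$. The error in the potentials is in fact bounded independently of $n$.

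\begin{prop}\label{sharp}
For all $\zeta\in\hyp$ we have $|U_{\tau_n}(\zeta)-d^nU_\nu(\zeta)|\le2\ell(\zeta)+C_0$. Consequently, for every test function $\varphi$,
\begin{equation}\label{test}
\Bigl|\int\varphi\,d\tau_n-d^n\int\varphi\,d\nu\Bigr|\le\int(2\ell+C_0)\,d|\Delta\varphi| .
\end{equation}
\end{prop}

\begin{proof}
Parametrize $[\alpha,\zeta]$ by arc length, $s\mapsto\zeta_s$. Put $G(x,y)=U_{(R^n)^*\delta_y}(x)$ and $e(s)=G(\zeta_s,\zeta_s)-U_{\tau_n}(\zeta_s)$. By \eqref{pull}, $G(x,\cdot)$ is $1$-Lipschitz on $[\alpha,\zeta]$. In particular $e$ is continuous, and $e(0)=0$.

Let $\cD$ be the disk with boundary $\zeta_s$ that contains $\zeta$. For small $\varepsilon>0$, Theorem \ref{bot} gives
\[
G(\zeta_{s+\varepsilon},\zeta_s)-G(\zeta_s,\zeta_s)=\varepsilon\,(R^n)^*\delta_{\zeta_s}(\cD)=\varepsilon\,\tau_n(\cD)=U_{\tau_n}(\zeta_{s+\varepsilon})-U_{\tau_n}(\zeta_s).
\]
Hence $|e(s+\varepsilon)-e(s)|\le\varepsilon$, and so $|G(\zeta,\zeta)-U_{\tau_n}(\zeta)|\le\ell(\zeta)$. Combining this with \eqref{pre} proves the first claim. For the second, write $\varphi=\varphi(\alpha)+U_{\Delta\varphi}$ and use Fubini's theorem.
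\end{proof}

Comparing potentials at distances $r-1$ and $r$ from $\alpha$, and using \eqref{holder}, we obtain
\begin{equation}\label{disk}
\tau_n\{x:\ip xy\ge r\}\le Cd^ne^{-r/C}+Cr\qquad(y\in\PK,\ r\ge1).
\end{equation}

We will apply \eqref{test} to truncated Birkhoff sums.

\begin{lemma}\label{trunc}
Let $u=c+U_\eta$, where $\eta$ is a finite combination of Dirac masses whose coefficients at type I points are negative. Let $j\le n$ and $|a|\le C_1n$. Then $\varphi=\max(S_ju-a,0)$ is a test function, $\Delta\varphi$ is supported in $\{\ell\le Cn\}$, and
\[
|\Delta\varphi|(X)\le2\sum_{i<j}(R^i)^*(\Delta u)^+\{S_ju>a\}\le Cd^j .
\]
Here $C$ depends only on $R$, $u$ and $C_1$.
\end{lemma}

\begin{proof}
We have $\Delta S_ju=\sum_{i<j}(R^i)^*\Delta u$. By \eqref{lip}, the atoms of this measure in $\hyp$ satisfy $\ell\le Cn$. The function $S_ju$ is locally constant off the span of $\alpha$ and the atoms. Beyond $\ell=Cn$ this span consists of rays to type I atoms, and along them $S_ju$ decreases with slope bounded away from zero. As $S_ju\le Cn$, the first two claims follow.

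Where $\varphi>0$ we have $\Delta\varphi=\Delta S_ju$. Elsewhere $\varphi$ attains its minimum, so $\Delta\varphi\le0$. Since $\Delta\varphi$ has total mass zero, the bound follows.
\end{proof}

The last argument also shows that $|\Delta\max(w,0)|(X)\le|\Delta w|(X)$ for every test function $w$.

\subsection{The proportion of repelling points}

Put
\[
m=\lfloor n^{1/10}\rfloor,\qquad j=n-m,\qquad a=n^{1/3}.
\]
For $|b|\le a+1$ let $\varphi_b=\min(1,\max(S_j\psi-b,0))$. Let $f$ be a test function with $0\le f\le1$. By Lemma \ref{trunc}, the Laplacian of $\min(f,\varphi_b)$ has total variation $O(d^j)$ and is supported in $\{\ell\le Cn\}$. So \eqref{test} gives
\begin{equation}\label{transfer}
d^{-n}\int\min(f,\varphi_b)\,d\tau_n=\int\min(f,\varphi_b)\,d\nu+O(nd^{-m}).
\end{equation}

\begin{lemma}\label{sandwich}
With this notation,
\[
\int_{\{S_j\psi\ge a+1\}}f\,d\nu-o(1)\ \le\ d^{-n}\sum_{x\in\Rep_n}f(x)\ \le\ \int_{\{S_j\psi>-a\}}f\,d\nu+o(1).
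\]
\end{lemma}

\begin{proof}
On $\Rep_n$ we have $S_j\psi>-Am$, so $\varphi_{-a}=1$ there for large $n$. The upper bound follows from \eqref{transfer}.

For the lower bound, discard the points $\zeta$ such that $\ip\zeta{R^i(c)}\ge m$ for some critical point $c\in\PK$ and some $1\le i\le m$. By \eqref{disk} they have $\tau_n$-mass $o(d^n)$. Let $\zeta$ be a remaining fixed point of $R^n$, and let $1\le i\le m$. The point $x=R^{n-i}(\zeta)$ satisfies $R^i(x)=\zeta$. By \eqref{lip}, $\ip xc\le m+Am$ for every critical point $c$, and so $\psi(x)\ge-Cm$. Therefore
\[
S_n\psi(\zeta)\ge S_j\psi(\zeta)-Cm^2 .
\]
If $\varphi_a(\zeta)>0$ and $n$ is large, the right-hand side is positive. By \eqref{sub}, $\zeta$ is then of type I, hence lies in $\Rep_n$ and has $\tau_n$-mass one. Now apply \eqref{transfer} with $b=a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
If $L\ne0$, the result follows from Lemma \ref{sandwich} and the ergodic theorem.

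Suppose $L=0$. Let
\[
\beta=\sum_{i\ge1}d^{-i}R^i_*\Ram,\qquad u=U_\beta,\qquad \phi=\psi+u\circ R-u .
\]
The measure $\beta$ has mass $2$. By \eqref{holder}, the functions $\psi$, $u$, $\phi$ lie in $L^2(\nu)$. Integrating \eqref{pull} against $\beta$ shows that $\phi$ is a constant plus $U_W$, where $W=R^*\beta-\beta-\Ram$. We have $R_*W=0$. By \eqref{pull} again, for $\nu$-almost every $y$,
\[
R_*U_W(y)=\int U_{R^*\delta_y}\,dW=\int U_{R^*\delta_\alpha}\,dW .
\]
Thus $R_*\phi$ is constant. As $\int\phi\,d\nu=0$, we get $R_*\phi=0$. In other words, $(\phi\circ R^i)_i$ is a stationary ergodic sequence of reverse martingale differences.

Assume first that $\phi\ne0$ in $L^2(\nu)$. By the martingale central limit theorem \cite{Gor}, $S_j\psi/\sqrt j$ converges in law to a nondegenerate centred Gaussian. By Eagleson's theorem \cite{Eag}, the same limit holds for every probability measure absolutely continuous with respect to $\nu$. Since $a=o(\sqrt n)$, both bounds in Lemma \ref{sandwich} tend to $\frac12\int f\,d\nu$. So $\theta=\frac12$.

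Assume now that $\phi=0$ almost everywhere. We show that $\beta(\{x\})=1$ for every $x\in\Rep_n$, so that there are at most two such points in all. Put $F=R^n$, $b=S_n\psi(x)>0$ and $\cD_i=\{y:\ip xy>r+ib\}$. For $r$ large, $F$ maps $\cD_{i+1}$ bijectively onto $\cD_i$. On $\cD_1$ it lowers $\ip\cdot\cdot$ by $b$, and $S_n\psi=b$ there.

Since $x\in J$, we can let $\mu_i$ be the normalized restriction of $\nu$ to $\cD_i$. Then $F_*\mu_{i+1}=\mu_i$. Also $u-u\circ F=b$ almost everywhere on $\cD_1$. Hence
\[
\int U_{\mu_i}\,d\beta=\int u\,d\mu_i=ib+O(1).
\]
On $\cD_i$ we have $U_{\mu_i}=ib+U_{\mu_0}\circ F^i$, with $U_{\mu_0}$ bounded. Off $\cD_i$ we have $U_{\mu_i}=\ip x\cdot\le r+ib$. So $U_{\mu_i}/(ib)$ is uniformly bounded and tends pointwise to the indicator function of $x$. Dominated convergence gives $\beta(\{x\})=1$.
\end{proof}

\subsection{Nonnegative Lyapunov exponent}

\begin{proof}[Proof of Theorem \ref{main} for $L\ge0$, and of Theorem \ref{conj}]
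By Theorem \ref{half} and its proof, $\Rep_n$ equidistributes to $\nu$, we have $\#\Rep_n\sim\theta d^n$ with $\theta\ge\frac12$, and
\begin{equation}\label{spread}
\nu\{S_j\psi>a\}\to\theta,\qquad \nu\{|S_j\psi|\le a+1\}\to0 .
\end{equation}
On $\hyp$ we have $S_j\psi\le\ell$. So \eqref{spread} excludes $\nu(\hyp)=1$, and $\nu(\PK)=1$ by ergodicity. Conditionally on $R(x)$, the point $x$ is then uniformly distributed on $d$ points. By Rokhlin's inequality, $h_\nu\ge\log d$.

Let $\mu$ be any invariant measure on $X$, let $f$ be a test function and let $s\in\mathbb R$. The weight $g=e^{sf}/(R_*e^{sf})\circ R$ satisfies $\cL_g1=1$. By Lemma \ref{entropy},
\[
h_\mu\le\int(\log R_*e^{sf}-sf)\,d\mu=\log d+s\int(d^{-1}R_*f-f)\,d\mu+O(s^2).
\]
So $h_\mu\le\log d$, and equality forces $R^*\mu=d\,\mu$. In that case $\mu$ is a convex combination of $\nu$ and a measure on the exceptional set. The latter has entropy zero, so $\mu=\nu$. This proves Theorem \ref{main} for $L\ge0$, and the uniqueness in Theorem \ref{conj}.

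It remains to show that $R^n$ has $o(d^n)$ repelling fixed points of type II. Each has $\tau_n$-mass at least $1$. For fixed $k$, at most $d^n/k$ of them have local degree greater than $k$. The others form an invariant set. By \eqref{disk}, all but $Cn(d^ne^{-m/C}+m)=o(d^n)$ of these have their whole orbit in the region where $\ip\cdot c<m$ for every critical point $c$. On such an orbit $|\psi|\le Cm$.

The function $\ell-\ell\circ R-\psi$ lies between $0$ and $A-\psi$, and it vanishes at all but $\log_2k$ of the $n$ steps of the orbit. Its sum over these $n$ steps is $-S_n\psi$. Therefore $|S_j\psi|\le Cm\log k+Cm^2\le a$ for large $n$. By \eqref{transfer} and \eqref{spread}, the number of such points is at most $\int(\varphi_{-a-1}-\varphi_a)\,d\tau_n=o(d^n)$. Let $k\to\infty$.
\end{proof}

\section{Negative Lyapunov exponent}\label{negative}

From now on $L<0$, and $b_1,b_2,b_3\in\PK$ are distinct repelling periodic points. In particular $\nu$ has no atoms. For a point $x$ of period $n$, write $\chi(x)=S_n\psi(x)/n$.

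We want to study the weights $\|R'\|^t$ for $t>0$. They vanish at the critical points, and this can cut a repelling cycle off from the rest of $J$. We first repair this by changing the metric.

\subsection{A change of metric}

Let $\cS$ be the set of $y\in J\cap\PK$ having only finitely many unramified iterated preimages. Every finite subset of $\cS$ lies in a finite set $Y$ such that all non-critical preimages of points of $Y$ are in $Y$. Counting preimages gives $d\,\#Y\le\#Y+2(2d-2)$. Hence $\#\cS\le4$.

Choose $\kappa\in(\frac23,1)$ such that
\begin{equation}\label{kappa}
(1-\kappa)\chi(x)<\tfrac13\chi(b_i)\qquad\text{for $i=1,2,3$ and all periodic }x\in\cS .
\end{equation}
Consider the measures $E$ on $\cS$, with point masses $E(x)\in[0,\kappa]$, for which
\[
Z:=\Ram+E-R^*E\ \ge0 .
\]
They form a nonempty compact family that is stable under pointwise maximum. Let $E$ be the largest one. Since $Z$ has mass $(d-1)(2-E(X))$, we have $E(X)\le2$. So one of the $b_i$, which we call $b$, has $E(b)\le\frac23$.

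Define
\[
\omega=\ell-U_E,\qquad \psi^*=\psi+U_E\circ R-U_E=\text{const}+(2-E(X))\,U_{R^*\delta_\alpha}-U_Z .
\]
The last expression defines a continuous function $X\to[-\infty,\infty)$, equal to $-\infty$ exactly on $\supp Z$. By \eqref{sub}, and because all point masses of $E$ are at most $\kappa$,
\begin{equation}\label{omega}
(1-\kappa)\ell-C\le\omega\le\ell,\qquad \psi^*\le\omega-\omega\circ R\quad\text{on }\hyp .
\end{equation}
Taking the limit along $[\alpha,x)$ shows that
\begin{equation}\label{cycle}
S_n\psi^*(x)=(1-E(x))\,n\chi(x)>0\qquad(x\in\Rep_n).
\end{equation}
By Remark \ref{cob}, $\psi^*$ and $\psi$ have the same integral for every non-atomic ergodic measure.

Call $x\in R^{-n}(y)$ a \textbf{free} preimage of $y$ if none of $x,\dots,R^{n-1}(x)$ lies in $\supp Z$. We allow $n=0$. Let $\cS_1$ be the set of $y\in J$ with only finitely many free preimages.

\begin{lemma}\label{free}
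We have $\cS_1\subset\cS$, and $E=\kappa$ at each point of $\cS_1$. The free preimages of any $y\in J\smallsetminus\cS_1$ are dense in $J$.
\end{lemma}

\begin{proof}
Let $y\in\cS_1$, and let $Y\subset\cS_1$ be the set of its free preimages. All preimages of a point of $\hyp$ are free, and they equidistribute to $\nu$. So $y\in\PK$. A non-critical point of $\supp Z$ lies in $\supp E\subset\cS$, and unramified preimages of points of $\cS$ lie in $\cS$. Hence the unramified iterated preimages of $y$ lie in $Y\cup\cS$. This shows that $\cS_1\subset\cS$.

For $x\in Y$ with $R^n(x)=y$, put $E'(x)=\deg_{R^n}(x)$, and put $E'=0$ off $Y$. This is well defined because $J$ contains no periodic critical point of type I. Off $\supp Z$ we have $E'\ge R^*E'$. If $E<\kappa$ on $Y$, then $E+\varepsilon E'$ would belong to our family for small $\varepsilon>0$, contradicting maximality. So $E=\kappa$ at some point of $Y$. If $Z(x)=0$, $E(x)=\kappa$ and $e=\deg_R(x)$, then
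\[
e\,E(R(x))\ge e-1+\kappa\ge e\kappa .
\]
Following the orbit from that point to $y$, we find $E(y)=\kappa$.

Finally let $y\in J\smallsetminus\cS_1$, and let $O$ be an open set meeting $J$. By equidistribution of preimages and compactness, $J\subset\bigcup_{i\le k}R^i(O)$ for some $k$. Choose a free preimage of $y$ outside the finite set $\bigcup_{i\le k}R^i(\supp Z)$. It has a free preimage in $O$.
\end{proof}

\subsection{The transfer operator}

Fix $t>0$. Put $g=e^{t\psi^*}$, $\cL=\cL_g$, $\Phi_n=\|\cL^n1\|_\infty$ and $\rho=r(g)$. By \eqref{cycle} applied to $b$,
\begin{equation}\label{rho}
\log\rho\ge t\chi(b)/3>0 .
\end{equation}
Fix $s\in(0,t)$ so small that $(t-s)Z(x)>s$ for all $x\in\supp Z$. Let $\cB$ be the Hilbert space of complex functions $\varphi(x)=\varphi(\alpha)+\int_\alpha^x\varphi'\,d\lambda$, with $\varphi'$ vanishing off countably many segments and
\[
N(\varphi)^2:=\int|\varphi'|^2e^{s\omega}\,d\lambda<\infty .
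\]
Its norm is given by $\|\varphi\|^2=|\varphi(\alpha)|^2+N(\varphi)^2$. Test functions span a dense subspace. By \eqref{omega} and the Cauchy--Schwarz inequality, $\|\varphi\|_\infty\le C\|\varphi\|$. So $\cB\subset C(X)$.

\begin{lemma}\label{ly}
The operator $\cL$ is bounded on $\cB$. Its spectral radius there is $\rho$, and its essential spectral radius is at most $\rho^{1-s/(2t)}<\rho$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a test function and $k\ge1$. In the derivative of $R^k_*(g_k\varphi)$, the weight $\deg_{R^k}$ cancels against the dilation of lengths. So for almost every $y$,
\[
|(\cL^k\varphi)'(y)|\le\sum_{R^k(x)=y}g_k(x)\bigl(|\varphi'|+|(\log g_k)'|\,|\varphi|\bigr)(x).
\]
For any $w\ge0$, Cauchy--Schwarz gives $(\sum_xg_kw)^2\le\Phi_k\sum_xg_kw^2/\deg_{R^k}$. Multiply by $e^{s\omega(y)}$ and integrate, using \eqref{change}. By \eqref{omega},
\[
g_k\,e^{s\omega\circ R^k}\le g_k^{1-s/t}e^{s\omega}\le\Phi_k^{1-s/t}e^{s\omega}.
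\]
We obtain
\begin{equation}\label{LY}
N(\cL^k\varphi)\le\Phi_k^{1-s/(2t)}N(\varphi)+\Bigl(\int|\varphi|^2\,d\pi_k\Bigr)^{1/2},
\qquad d\pi_k=\Phi_k\,g_k^{1-s/t}\,|(\log g_k)'|^2e^{s\omega}\,d\lambda .
\end{equation}
The measure $\pi_k$ is carried by a quasi-finite subgraph. Its density decays exponentially along the infinite rays, by the choice of $s$. So $\pi_k$ is finite, and $\cL$ is bounded on $\cB$.

The unit ball of $\cB$ is uniformly bounded, and equicontinuous on each finite subgraph. It is therefore totally bounded for the seminorm $|\cL^k\varphi(\alpha)|+\|\varphi\|_{L^2(\pi_k)}$. By \eqref{LY}, $\cL^k$ maps it into finitely many sets of diameter at most $3\Phi_k^{1-s/(2t)}$. Nussbaum's formula, used as in \cite{Hen}, now gives the bound on the essential spectral radius.

The spectral radius on $\cB$ is at least $\rho$ because $1\in\cB$. It is at most $\rho$ because eigenfunctions in $\cB$ are continuous.
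\end{proof}

Let $V$ be the sum of the generalized eigenspaces for the eigenvalues of modulus $\rho$. It is finite-dimensional. Let $\Pi:\cB\to V$ be the spectral projection.

\begin{lemma}\label{fatou}
If $\varphi\in\cB$ vanishes on $J$, then $\Pi\varphi=0$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be a test function vanishing on $J$, and fix $y\in\hyp$. We claim that $\cL^nf(y)$ is bounded in $n$. By \eqref{pre},
\[
R^n_*f(y)=\int\bigl(U_{(R^n)^*\delta_y}-d^nU_\nu\bigr)\,d\Delta f=O(1).
\]
So it suffices to bound $g_n(x)$ when $R^n(x)=y$ and $f(x)>0$. Let $\zeta$ be the retraction of $x$ to a fixed finite subgraph containing $\alpha$, off which $f$ is locally constant. If $x\ne\zeta$, the disk at $\zeta$ containing $x$ misses $J$. In any case $U_\nu(x)=U_\nu(\zeta)$. By \eqref{pre},
\[
\ell(x)-\ell(\zeta)\le U_{(R^n)^*\delta_y}(x)-U_{(R^n)^*\delta_y}(\zeta)\le2\ell(y)+2C_0 .
\]
Thus $\ell(x)$ is bounded, and so is $g_n(x)\le e^{t(\omega(x)-\omega(y))}$. This proves the claim.

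We may assume that $\varphi$ is real. As $\varepsilon\to0$, the functions
\[
\varphi_\varepsilon=\max(\varphi-\varepsilon,0)-\max(-\varphi-\varepsilon,0)
\]
tend to $\varphi$ in $\cB$. Each $|\varphi_\varepsilon|$ is dominated by some $f$ as above. Hence $\cL^n\Pi\varphi_\varepsilon(y)=o(\rho^n)$ for every $y\in\hyp$. Evaluations at finitely many points of $\hyp$ define a norm on $V$, and all eigenvalues on $V$ have modulus $\rho$. So $\Pi\varphi_\varepsilon=0$, and $\Pi\varphi=0$.
\end{proof}

\begin{prop}\label{pf}
The number $\rho$ is a simple eigenvalue of $\cL$ on $\cB$, and the rest of the spectrum lies in a disk of smaller radius. There are a probability measure $\fm$ with support $J$, and a function $H\ge0$ in $\cB$ that is positive on $J\smallsetminus\cS_1$, such that $\rho^{-n}\cL^n\varphi\to\fm(\varphi)H$ for all $\varphi\in\cB$.
\end{prop}

\begin{proof}
By Lemma \ref{fatou}, $V$ embeds in $C(J)$. So the positive operator $\cL$ has spectral radius $\rho$ on $C(J)$, and there is a probability measure $\fm$ on $J$ with $\cL^*\fm=\rho\,\fm$. Its support contains the free preimages of each of its points.

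Suppose that $\supp\fm\subset\cS_1$. Then $\rho\,\fm(\{x\})=\deg_R(x)g(x)\fm(\{R(x)\})$ for all $x$. So the support contains a cycle, of some period $n$, on which $g_n=\rho^n$. This contradicts \eqref{kappa}, \eqref{cycle} and \eqref{rho}, because $E=\kappa$ on $\cS_1$. By Lemma \ref{free}, $\supp\fm=J$.

Let $\cL\varphi=\varsigma\rho\varphi$ with $|\varsigma|=1$ and $0\ne\varphi\in\cB$. Then $\cL|\varphi|\ge\rho|\varphi|$, and integrating against $\fm$ shows that equality holds on $J$. The zero set of $\varphi$ in $J$ is therefore stable under taking free preimages. It is not all of $J$ by Lemma \ref{fatou}, so it lies in $\cS_1$.

Equality in the triangle inequality now shows that $v=\varphi/|\varphi|$ satisfies $v=\varsigma\,v\circ R$ on $J$, off a finite set. Since $\nu$ is mixing and non-atomic, $\varsigma=1$ and $v$ is constant $\nu$-almost everywhere. By continuity, $\varphi$ is a constant multiple of $|\varphi|$ on $J$. In particular $\fm(\varphi)\ne0$.

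So $\rho$ is the only eigenvalue of modulus $\rho$, and $\fm$ is injective on its eigenspace, which therefore has dimension one. There is no Jordan block, because $\fm$ vanishes on the image of $\cL-\rho$. Take $H=\Pi1$.
\end{proof}

Write $P(t)=\log\rho$ and $\mu_t=H\fm$. By Proposition \ref{pf}, $\mu_t$ is an invariant, mixing probability measure with support $J$. As $J$ is infinite, $\mu_t$ has no atoms.

For a test function $f$, let $\cL_{t,\sigma}$ be the operator with weight $e^{t\psi^*+\sigma f}$. Let $(t,\sigma)$ range over a complex neighbourhood of a real point $(t_0,0)$, with $s$ fixed. The proof of \eqref{LY} for $k=1$ shows that these operators are locally uniformly bounded on $\cB$. Each $\cL_{t,\sigma}\varphi(y)$ is holomorphic in $(t,\sigma)$, so the family is holomorphic. By analytic perturbation theory \cite[Ch.~VII]{Kato}, the leading eigenvalue continues to a holomorphic simple eigenvalue $e^{P(t,\sigma)}$, and the spectral gap persists. For real $t>0$ and small real $\sigma$,
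\begin{equation}\label{pert}
P'(t)=\int\psi^*\,d\mu_t,\qquad \partial_\sigma P(t,0)=\int f\,d\mu_t,\qquad \|\cL_{t,\sigma}^n1\|_\infty\le Ce^{nP(t,\sigma)} .
\end{equation}

\subsection{The measure of maximal entropy}

\begin{prop}\label{measure}
The function $P$ attains its minimum on $(0,\infty)$ at a unique point $t_*$, and $0<P(t_*)<\log d$. The measure $\mu_R:=\mu_{t_*}$ is carried by $\PK$, has entropy $P(t_*)$, and satisfies $\int\psi\,d\mu_R=0$. Every other invariant measure carried by $\PK$ has smaller entropy.
\end{prop}

\begin{proof}
\emph{The minimum.} The function $P$ is real analytic, and convex by H\"older's inequality. It is positive and tends to infinity by \eqref{rho}. Jensen's inequality, applied to $\int\cL^n1\,d\nu=d^n\int e^{tS_n\psi^*}d\nu$, gives $P(t)\ge\log d+tL$.

The function $S_n\psi^*$ is subharmonic off $R^{-n}(\alpha)$, and hence so is $e^{tS_n\psi^*}$. Thus $\cL^n1$ is subharmonic off $\alpha$, and attains its maximum at $\alpha$. This gives $P(t)\le\frac1n\log\cL^n1(\alpha)$. At $t=0$ the right-hand side equals $\log d$ and has derivative
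\[
\frac1n\sum_{i=1}^nd^{-i}\int\psi^*\,d(R^i)^*\delta_\alpha .
\]
Since $\psi^*$ is upper semicontinuous, the upper limit of this quantity is at most $L<0$. So $P(t)<\log d$ for small $t>0$, while $P(t)\to\log d$ as $t\to0$. Hence $P$ has a minimum at some $t_*>0$, with $P'(t_*)=0$ and $P'>0$ on $(t_*,\infty)$. By convexity and analyticity, $t_*$ is unique. By \eqref{pert}, $\int\psi\,d\mu_R=\int\psi^*d\mu_R=0$.

\emph{The measure is carried by $\PK$.} Otherwise $\mu_R(\hyp)=1$, by ergodicity. By \eqref{omega} and Remark \ref{cob}, $\psi^*=\omega-\omega\circ R$ almost everywhere. For small real $y$, mixing gives
\[
\int e^{iyS_n\psi^*}d\mu_R\longrightarrow\Bigl|\int e^{iy\omega}\,d\mu_R\Bigr|^2\ne0 .
\]
The left-hand side equals
\[
e^{-nP(t_*)}\,\fm\bigl(\cL^n_{t_*+iy,0}H\bigr)=c(y)\,e^{n(P(t_*+iy)-P(t_*))}+o(1)
\]
for some constant $c(y)$. Therefore $P(t_*+iy)=P(t_*)$ for all small $y$. Then $P$ is constant, which is false.

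\emph{Its entropy.} Almost every point is now of type I and non-critical. Conditionally on $R(x)$, the point $x$ has probability $p(x)=g(x)H(x)/(\rho H(R(x)))$. By Rokhlin's inequality and Remark \ref{cob},
\[
h_{\mu_R}\ge-\int\log p\,d\mu_R=P(t_*)-t_*\int\psi^*d\mu_R=P(t_*).
\]

\emph{Uniqueness.} Let $\mu$ be ergodic, carried by $\PK$, and of positive entropy. Then $\int\psi^*d\mu\ge0$ by Lemma \ref{nonneg}. For every test function $f$ and small $\sigma$, Lemma \ref{entropy} and \eqref{pert} give
\[
h_\mu+\sigma\int f\,d\mu\le P(t_*,\sigma)=P(t_*)+\sigma\int f\,d\mu_R+O(\sigma^2).
\]
So $h_\mu\le P(t_*)$, and equality forces $\mu=\mu_R$. The general case follows by ergodic decomposition.
\end{proof}

\subsection{Equidistribution of repelling points}

Write $h_R=P(t_*)$.

\begin{lemma}\label{lower}
We have $\liminf\frac1n\log\#\Rep_n\ge h_R$.
\end{lemma}

\begin{proof}
Fix $t>t_*$ and $\varepsilon>0$. Put $\chi=P'(t)=\int\psi\,d\mu_t>0$. By Remark \ref{cob}, $\mu_t$ is carried by $\PK$. For almost every backward orbit $(x_{-n})_{n\ge0}$ in the natural extension,
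\[
\tfrac1nS_n\psi(x_{-n})\to\chi,\qquad\tfrac1n\psi(x_{-n})\to0 .
\]
So there are $r>0$, a ball $D$ of radius $r$ disjoint from $\cS$, and a set $\Lambda$ of backward orbits of positive measure, such that on $\Lambda$:
\begin{itemize}
\item $x_0\in D$;
\item $r_n:=re^{-S_n\psi(x_{-n})}<e^{-2A+\psi(x_{-n})}$ for all $n\ge1$;
\item $0<S_n\psi(x_{-n})\le n(\chi+\varepsilon)$ for all $n\ge n_0$.
\end{itemize}
By Lemma \ref{taylor}, $R^n$ is a similarity from $D'=B(x_{-n},r_n)$ onto $D$. If $x_{-n}\in D$ and $n\ge n_0$, then $D'\subset D$, and the inverse similarity has a fixed point. That point lies in $D'\cap\Rep_n$. Two such balls $D'$ are equal or disjoint.

The natural extension is mixing. So for all large $n$, the orbits in $\Lambda$ with $x_{-n}\in D$ have measure bounded below, and hence so does the union of the balls $D'\subset D$. On each of them $S_n\psi$ is constant, and $S_n\psi^*\le S_n\psi+\sup_DU_E$. Since $\cL^*\fm=\rho\,\fm$,
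\[
\mu_t(D')\le\|H\|_\infty\,\rho^{-n}\sup_{D'}g_n\le Ce^{-n(P(t)-t\chi-t\varepsilon)} .
\]
Thus $\liminf\frac1n\log\#\Rep_n\ge P(t)-tP'(t)-t\varepsilon$. Let $\varepsilon\to0$, and then $t\to t_*$.
\end{proof}

\begin{lemma}\label{upper}
Let $f$ be a test function, let $\sigma$ be real and small, and put $u=t_*\psi^*+\sigma f$. For $|a|\le C_1n$,
\[
\tau_n\{S_nu\ge a\}\le Cn^2e^{nP(t_*,\sigma)-a}.
\]
\end{lemma}

\begin{proof}
Let $\varphi=\max(S_nu-a+1,0)$. Then $\varphi\ge1$ on the set in question, and $\varphi\le e^{S_nu-a+1}$. By \eqref{pert},
\[
d^n\int\varphi\,d\nu\le e^{1-a}\int\cL_{t_*,\sigma}^n1\,d\nu\le Ce^{nP(t_*,\sigma)-a}.
\]
By Lemma \ref{trunc} and \eqref{pert},
\[
|\Delta\varphi|(X)\le2e^{1-a}\sum_{i<n}\int(\cL_{t_*,\sigma}^i1)\,e^{S_{n-i}u}\,d(\Delta u)^+\le Cne^{nP(t_*,\sigma)-a}.
\]
Since $\Delta\varphi$ is supported in $\{\ell\le Cn\}$, the claim follows from \eqref{test}.
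\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $L<0$]
The statements about $\mu_R$ are contained in Propositions \ref{pf} and \ref{measure}. By \eqref{cycle}, $S_n\psi^*>0$ on $\Rep_n$. Lemma \ref{upper} with $\sigma=a=0$ gives $\#\Rep_n\le Cn^2e^{nh_R}$. Together with Lemma \ref{lower}, this shows that $\frac1n\log\#\Rep_n\to h_R$.

Let $f$ be a test function with $\int f\,d\mu_R=0$, and let $\varepsilon>0$. By \eqref{pert}, there are $\sigma>0$ and $\delta>0$ such that $P(t_*,\sigma)-\sigma\varepsilon\le h_R-\delta$. Lemma \ref{upper} with $a=n\sigma\varepsilon$ gives
\[
\#\{x\in\Rep_n:S_nf(x)\ge n\varepsilon\}\le Cn^2e^{n(h_R-\delta)}=o(\#\Rep_n).
\]
The function $R$ permutes $\Rep_n$, so $f$ and $S_nf/n$ have the same average over $\Rep_n$. The upper limit of this average is therefore at most $\varepsilon$. Applying this to $\pm f$ shows that the average tends to $0$. Test functions are dense in $C(X)$, so $\Rep_n$ equidistributes to $\mu_R$.
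\end{proof}

\end{document}
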